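\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newenvironment{proof}{{\noindent\bf Proof.}}{\hfill $\Box$ \medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\large\bf The Keller--Segel particle system after collapse\\ as a constrained martingale problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Keller--Segel particle system, $N$ planar Brownian particles attract one another with a force inversely proportional to their distance. If the attraction is supercritical, a group of particles collapses to a point in finite time, and the existing constructions stop there. Fournier and Jourdain proposed a continuation in which large groups merge when they collide while small ones separate. They conjectured that it is the limit of the systems with a regularized force.

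We prove this conjecture. For every number of particles, every strength of attraction and every initial configuration, the continued system exists for all time, is unique in distribution and is a strong Markov process. It is the limit both of systems with a smoothed force and of systems of hard spheres of vanishing diameter. The results hold in every dimension $d\geq2$.

The proof regards a collapsed group as sitting on the boundary of the state space, where a control keeps its moment of inertia from becoming negative. This leads to a constrained martingale problem. Following Costantini and Kurtz, we study it on a slower clock, which makes the set of solutions compact, and we then compare its extremal solutions.
\end{abstract}

\section{Introduction}\label{intro}

Let $W^1,\ldots,W^N$ be independent Brownian motions in $\R^d$, $d\geq2$, and let $a>0$. The Keller--Segel particle system is, formally, the solution of
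\begin{equation}\label{ks}
dX^i=dW^i-a\sum_{j\neq i}\frac{X^i-X^j}{|X^i-X^j|^2}\,dt,\qquad i=1,\ldots,N.
\end{equation}
For $d=2$ and $a=\theta/N$, this is the microscopic version of the parabolic-elliptic model of chemotaxis \cite{KS70}, whose solutions of unit mass blow up when $\theta>2$. The particle system has a blow-up of its own. If a group of $k$ particles is left to itself, the sum of their squared distances from their center of mass is formally a squared Bessel process of dimension
\begin{equation}\label{dim}
\delta(k)\equiv(k-1)(d-ak).
\end{equation}
We call a group of $k\geq2$ particles {\em light\/} if $ak<d$ and {\em heavy\/} if $ak\geq d$. A light group that collapses to a point should separate at once, and a heavy one should stay together. If $N\geq2$ and $aN\geq d$, then (\ref{ks}) has no global solution in the usual sense.

Continuations of the partial differential equation past blow-up, with moving point masses, were studied in \cite{Vel04,DS09}. Particle methods in which colliding particles merge were developed in \cite{HS09,Fat13}. In \cite{HS11}, subsequential limits of regularized particle systems are described by equations that contain a defect measure.

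Fournier and Jourdain \cite{FJ17} proposed a precise dynamics. The particles of a heavy group that collide are replaced by a single particle carrying their total mass, and light collisions take no time. Between collisions, particles of masses $k_1,\ldots,k_p$ at $\xi^1,\ldots,\xi^p$ move according to
\begin{equation}\label{masses}
d\xi^l=k_l^{-1/2}\,d\beta^l-a\sum_{n\neq l}k_n\frac{\xi^l-\xi^n}{|\xi^l-\xi^n|^2}\,dt,
\end{equation}
where the $\beta^l$ are independent Brownian motions. They argued heuristically that this process should be the limit of (\ref{ks}) when $|X^i-X^j|^2$ is replaced by $|X^i-X^j|^2+\epsilon^2$ and $\epsilon\to0$.

The rigorous results for $d=2$ stop short of this. In \cite{FJ17} the case $N=2$ is treated in detail. For $N\geq3$, a global weak solution is constructed there when $aN\leq2(N-2)/(N-1)$, the range in which three particles never meet. Cattiaux and P\'ed\`eches \cite{CP16} obtain existence and uniqueness in distribution in essentially the same range. The closest work on the supercritical case is by Fournier and Tardy \cite{FT25}. They construct the process by Dirichlet forms up to the first heavy collision, and they describe the multiple collisions that precede it. To our knowledge, for general $N$, neither uniqueness through multiple collisions, nor the continuation after the first heavy collision, nor the convergence of the regularized systems has been established.

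We prove all three. The dynamics of Fournier and Jourdain is formulated in Definition \ref{ksdef}. Theorem \ref{main} states that, for all $N$, $a$ and $d\geq2$ and from every initial configuration, it exists, is unique in distribution and is strong Markov. Theorem \ref{soft} gives the conjectured convergence, and Theorem \ref{hard} shows that hard spheres have the same limit. The number of particles is fixed throughout, and we make no claim about the limit $N\to\infty$.

The method comes from the work of Costantini and Kurtz \cite{CK19} on constrained martingale problems, which builds on \cite{Kur91} and is aimed mainly at reflecting diffusions. They let the boundary control use up time on a slower clock. The resulting controlled problem has a compact set of solutions, so that one can optimize over it as in Krylov's selection \cite{Kry73}.

Equation (\ref{ks}) has no visible boundary, but one appears when the test functions are chosen suitably. Near a collision, ours depend only on the centers of mass and the moments of inertia of the colliding groups. The generator of (\ref{ks}) maps these to continuous functions. At a heavy collision it tries to make a moment of inertia negative, and the effect of any of our regularizations is a control that prevents this. The slower clock lets us pass to the limit with no a priori estimate on that control.

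In Section \ref{controlled} we set up the controlled problem, prove compactness and compute the total control. In Section \ref{constrained} we return to the original clock and show that the constrained problem is equivalent to the dynamics of Fournier and Jourdain. The use of centers of mass and moments of inertia follows \cite{FJ17,FT25}.

Section \ref{uniq} proves uniqueness by induction on $N$. Separated groups are decoupled by Girsanov's theorem, as in \cite{FT25}. The exit from a collision of all the particles is studied through the chain of hitting points of concentric spheres, an idea of \cite{BP87} and \cite{KW91}; see also \cite{TW93}. Only the first step of the selection procedure is needed: we select solutions that maximize and minimize a discounted reward, and we show that the two values agree.

Section \ref{examples} applies the results to two families of regularizations.

\subsection{Notation}

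\begin{itemize}
\item[] $E\equiv(\R^d)^N$ is the space of configurations $x=(x^1,\ldots,x^N)$, and $\nabla_i$ is the gradient in $x^i$. We set $b(z)\equiv-az/|z|^2$ for $z\neq0$, and $b(0)\equiv0$.

\item[] For nonempty $S\subset\{1,\ldots,N\}$,
\[
m_S(x)\equiv\frac1{|S|}\sum_{i\in S}x^i,\qquad I_S(x)\equiv\sum_{i\in S}|x^i-m_S(x)|^2.
\]
The subscript is dropped when $S=\{1,\ldots,N\}$, and $E_*\equiv\{x:I(x)=0\}$.

\item[] The {\em clusters\/} of $x$ are the classes of the equivalence relation $x^i=x^j$ on $\{1,\ldots,N\}$. They form a partition $\pi(x)$. A cluster is a singleton, light or heavy.

\item[] $\Pi(x)$ is the orthogonal projection of $E$ onto the vectors that are constant on each cluster of $x$.

\item[] $S$ is {\em isolated\/} at $x$ if it is a union of clusters of $x$. The open set of all such $x$ is denoted by $O_S$.

\item[] Filtrations are complete and right continuous. Spaces of continuous paths carry the topology of locally uniform convergence. The symbol $\|\cdot\|$ stands for the supremum norm of a function and for the total variation norm of a measure.
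\end{itemize}

\section{The controlled martingale problem}\label{controlled}

Let $\mathcal A$ be the set of $f\in C^\infty(E)$ such that every $x\in E$ has a neighborhood on which
\begin{equation}\label{local}
f=\varphi\big((m_S,I_S)_{S\in\pi(x)}\big)
\end{equation}
for some $C^\infty$ function $\varphi$. Let $\D$ consist of the elements of $\mathcal A$ that are constant outside a compact set. A smooth function of finitely many elements of $\mathcal A$ is again in $\mathcal A$, and the same is true of $\D$.

For each $x$, choose $r_x>0$ so small that every cluster of $x$ is isolated throughout the closed ball of radius $2r_x$ around $x$. Let $U_x$ be the open ball of radius $r_x$. Let $\chi_x(y)\geq0$ be a smooth function of $|y-x|^2$ that equals $1$ on $U_x$ and vanishes for $|y-x|\geq2r_x$.

\begin{lemma}\label{test}
\begin{itemize}
\item[a)] For every $x$ and every smooth $\varphi$, the product of $\chi_x$ and the right side of (\ref{local}) belongs to $\D$. The algebra $\D$ separates points, and $|x|^2$ belongs to $\mathcal A$.
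\item[b)] If $f\in\mathcal A$, then $\Pi\nabla f=\nabla f$. For $i\neq j$, the function
\[
B_{ij}f(x)\equiv\frac{(x^i-x^j)\cdot(\nabla_if(x)-\nabla_jf(x))}{|x^i-x^j|^2}
\]
extends continuously to $E$. If $i,j\in S\in\pi(x)$, then $B_{ij}f=2\,\partial\varphi/\partial I_S$ near $x$.
\end{itemize}
\end{lemma}

\begin{proof}
If $S$ is the disjoint union of sets $T$, then
\begin{equation}\label{split}
m_S=\frac1{|S|}\sum_T|T|\,m_T,\qquad I_S=\sum_T\big(I_T+|T|\,|m_T-m_S|^2\big).
\end{equation}
In addition,
\[
|y-x|^2=\sum_{S\in\pi(x)}\big(I_S(y)+|S|\,|m_S(y)-m_S(x)|^2\big).
\]
At each $y$ in the support of $\chi_x$, the clusters of $x$ are unions of clusters of $y$. This gives the first assertion. Since $r_x$ can be taken arbitrarily small, $\D$ separates points. For any partition, $|x|^2=\sum_S(I_S+|S||m_S|^2)$, so $|x|^2\in\mathcal A$.

If $i,j\in S\in\pi(x)$, then (\ref{local}) gives $\nabla_if(y)-\nabla_jf(y)=2(y^i-y^j)\,\partial\varphi/\partial I_S$ for $y$ near $x$. This proves b).
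\end{proof}

For $f\in\mathcal A$, define
\[
Af\equiv\frac12\Delta f-a\sum_{i<j}B_{ij}f.
\]
Away from collisions, $A$ is the generator of (\ref{ks}), and $B_{ij}$ pushes particles $i$ and $j$ apart along the line that joins them. If $f\in\D$, then $Af$ and $B_{ij}f$ are continuous and have compact support.

\begin{definition}\label{ctrl}
Let $\epsilon\geq0$. A continuous process $(Y,\lambda_0,(\lambda_{ij})_{i<j})$, with $Y$ in $E$, is an {\em $\epsilon$-solution of the controlled martingale problem\/} if it is adapted to a filtration for which the following hold. The processes $\lambda_0$ and $\lambda_{ij}$ are nondecreasing and start from $0$,
\[
\lambda_0(t)+\sum_{i<j}\lambda_{ij}(t)=t,\qquad\int_0^t\one_{\{|Y^i-Y^j|>\epsilon\}}\,d\lambda_{ij}\leq\epsilon t,
\]
and, for every $f\in\D$,
\begin{equation}\label{ctrlmg}
f(Y(t))-f(Y(0))-\int_0^tAf(Y)\,d\lambda_0-\sum_{i<j}\int_0^tB_{ij}f(Y)\,d\lambda_{ij}
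\end{equation}
is a martingale.
\end{definition}

\begin{remark}\label{bracket}
For $\epsilon=0$ this is a problem of the type introduced in Definition 2.1 of \cite{CK19}. The interior is the set of configurations with no collision, and the admissible controls at $x$ are the pairs $\{i,j\}$ with $x^i=x^j$.

The operators $B_{ij}$ obey the product rule, and $A(fg)=fAg+gAf+\nabla f\cdot\nabla g$. Hence the martingales (\ref{ctrlmg}) for $f$ and $g$ have covariation $\int\nabla f\cdot\nabla g\,(Y)\,d\lambda_0$.
\end{remark}

\begin{lemma}\label{compact}
Let $\epsilon_n\to0$ and $x_n\to x$. Every sequence of $\epsilon_n$-solutions of the controlled problem with $Y_n(0)=x_n$ is relatively compact in distribution, and its limit points are $0$-solutions.
\end{lemma}

\begin{proof}
We argue as in Lemma 2.8 of \cite{CK19}. We have $A|x|^2\leq Nd$ and $B_{ij}|x|^2=2\leq Nd$. Applying (\ref{ctrlmg}) to an element of $\D$ that equals $|x|^2$ on the ball of radius $R$ gives
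\[
\PP\Big\{\sup_{s\leq t}|Y_n(s)|\geq R\Big\}\leq\frac{|x_n|^2+Ndt}{R^2}.
\]
For $f\in\D$, the process $f(Y_n)$ is a martingale plus a Lipschitz process whose Lipschitz constant depends only on $f$. By the Stone--Weierstrass theorem, the algebra $\D$ is dense in $C_b(E)$ for locally uniform convergence. These three facts imply relative compactness of $\{Y_n\}$ in the Skorohod topology (\cite{EK86}, Theorems 3.9.1 and 3.9.4). As the paths are continuous, relative compactness holds in the locally uniform topology too. The remaining components are Lipschitz with constant $1$.

For fixed $t$, (\ref{ctrlmg}) is a bounded continuous functional of the path, so the martingale property passes to the limit. If $\psi:[0,\infty)\to[0,1]$ is continuous and vanishes near $0$, then $\int_0^t\psi(|Y^i-Y^j|)\,d\lambda_{ij}\leq\epsilon_nt$ for the $n$th solution, for large $n$. Therefore, in the limit, $d\lambda_{ij}$ is carried by $\{Y^i=Y^j\}$.
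\end{proof}

We will twice use the functions of Yamada and Watanabe \cite{YW71}. These are $g_n\in C^\infty(\R)$ that vanish on a neighborhood of $(-\infty,0]$ and satisfy
\begin{equation}\label{yw}
0\leq g_n'\leq1,\qquad g_n'=1\ \mbox{on }[1/n,\infty),\qquad0\leq r\,g_n''(r)\leq1/n.
\end{equation}
They exist because $1/r$ is not integrable at $0$.

The next lemma shows that the control does no more than cancel the negative drift of a collapsed cluster. It takes the place of Lemma 6.8 of \cite{CK19}.

\begin{lemma}\label{balance}
For every $0$-solution of the controlled problem and every $S$ with $|S|\geq2$, almost surely,
\begin{equation}\label{bal}
\one_{\{S\in\pi(Y)\}}\Big(\delta(|S|)\,d\lambda_0+2\sum_{i<j,\ i,j\in S}d\lambda_{ij}\Big)=0
\end{equation}
as a measure on $[0,\infty)$. In particular, $d\lambda_0$ does not charge the times at which $Y$ has a light cluster, and
\[
\lambda_0(t)-\lambda_0(s)\geq\frac{t-s}{1+aN^2},\qquad s\leq t.
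\]
\end{lemma}

\begin{proof}
Let $f\in\D$ be nonnegative. Its Hessian is bounded, so $|\nabla f|^2\leq Cf$. Apply It\^o's formula to $g_n(f(Y))$. By Remark \ref{bracket} and (\ref{yw}), the second order term is at most $Ct/n$. Letting $n\to\infty$,
\[
f(Y(t))-f(Y(0))=\int_0^t\one_{\{f(Y)>0\}}\,df(Y).
\]
Thus $\int\one_{\{f(Y)=0\}}\,df(Y)$ vanishes identically, and so does its finite variation part:
\begin{equation}\label{zero}
\one_{\{f(Y)=0\}}\Big(Af(Y)\,d\lambda_0+\sum_{i<j}B_{ij}f(Y)\,d\lambda_{ij}\Big)=0.
\end{equation}

Let $S\in\pi(x)$ and $k=|S|$, and take $f=\chi_xI_S$. Consider $y\in U_x$ with $S\in\pi(y)$. Then $f(y)=0$, $\nabla f(y)=0$ and $\frac12\Delta f(y)=d(k-1)$. Moreover, $B_{ij}f(y)$ is $2$ if $i,j\in S$ and is $0$ otherwise. Hence $Af(y)=\delta(k)$. Countably many such balls $U_x$ cover $\{y:S\in\pi(y)\}$, so (\ref{zero}) yields (\ref{bal}).

If $S$ is light, both terms in (\ref{bal}) are nonnegative, so both vanish. Since $d\lambda_{ij}$ is carried by the times at which $i$ and $j$ belong to one cluster, summing over $S$ gives
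\[
\sum_{i<j}d\lambda_{ij}=\frac12\sum_{S\ {\rm heavy}}\one_{\{S\in\pi(Y)\}}\,|\delta(|S|)|\,d\lambda_0\leq aN^2\,d\lambda_0.
\]
The last assertion follows.
\end{proof}

\section{The constrained martingale problem and the particle system}\label{constrained}

We now undo the change of clock.

\begin{definition}\label{constr}
Let $\epsilon\geq0$. A continuous adapted process $X$ in $E$ is an {\em $\epsilon$-solution of the constrained martingale problem\/} if there are continuous, adapted, nondecreasing processes $\Lambda_{ij}$, $i<j$, starting from $0$, such that
\[
\int_0^t\one_{\{|X^i-X^j|>\epsilon\}}\,d\Lambda_{ij}\leq\epsilon t
\]
and, for every $f\in\D$,
\begin{equation}\label{constrmg}
M_f(t)\equiv f(X(t))-f(X(0))-\int_0^tAf(X)\,ds-\sum_{i<j}\int_0^tB_{ij}f(X)\,d\Lambda_{ij}
\end{equation}
is a local martingale.
\end{definition}

\begin{theorem}\label{timechange}
\begin{itemize}
\item[a)] Almost surely, a $0$-solution of the constrained problem has no light cluster at almost every time.
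\item[b)] Let $\epsilon_n\to0$ and $x_n\to x$. Every sequence of $\epsilon_n$-solutions of the constrained problem with $X_n(0)=x_n$ is relatively compact in distribution, and its limit points are distributions of $0$-solutions.
\item[c)] From every $x\in E$ there is a $0$-solution of the constrained problem.
\end{itemize}
\end{theorem}

\begin{proof}
Given an $\epsilon$-solution $X$, let $\lambda_0$ be the inverse of $t\mapsto t+\sum_{i<j}\Lambda_{ij}(t)$, and set $Y\equiv X\circ\lambda_0$ and $\lambda_{ij}\equiv\Lambda_{ij}\circ\lambda_0$. Each $\lambda_0(t)$ is a stopping time bounded by $t$. The local martingale $M_f\circ\lambda_0$ equals (\ref{ctrlmg}). It is bounded on bounded intervals, so it is a martingale. We have thus obtained an $\epsilon$-solution of the controlled problem, and a) follows from Lemma \ref{balance}.

For b), apply this construction to each $X_n$. By Lemma \ref{compact}, along a subsequence, the controlled processes converge to a $0$-solution $(Y,\lambda_0,(\lambda_{ij}))$. By Lemma \ref{balance}, $\lambda_0$ is a homeomorphism of $[0,\infty)$. If increasing homeomorphisms of $[0,\infty)$ converge locally uniformly to a homeomorphism, so do their inverses. Hence $X_n$ converges in distribution to $X\equiv Y\circ\lambda_0^{-1}$. Each $\lambda_0^{-1}(t)$ is a bounded stopping time, so $X$ is a $0$-solution with $\Lambda_{ij}\equiv\lambda_{ij}\circ\lambda_0^{-1}$.

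For c), replace $b(z)$ in (\ref{ks}) by the bounded function $(1\wedge n|z|)\,b(z)$, and let $X_n$ be a weak solution starting from $x$. By It\^o's formula, $X_n$ is a $1/n$-solution with $d\Lambda_{ij}=a(1-n|X_n^i-X_n^j|)^+dt$. Now apply b).
\end{proof}

The drift in (\ref{ks}) need not be integrable along a path that goes through a collision. However, the forces inside a group cancel in the equation for its center of mass. This is all that we retain of (\ref{ks}).

\begin{definition}\label{ksdef}
Let $X$ be a continuous, $\{\F_t\}$-adapted process in $E$, and let $W$ be a standard $\{\F_t\}$-Brownian motion in $E$. We call $(X,W)$ a {\em Keller--Segel system\/} if the following hold almost surely.
\begin{itemize}
\item[a)] For every $S$ and every interval $[s,t]$ during which $X$ stays in $O_S$,
\[
\sum_{i\in S}\big(X^i(t)-X^i(s)\big)=\sum_{i\in S}\big(W^i(t)-W^i(s)\big)+\int_s^t\sum_{i\in S,\,j\notin S}b(X^i-X^j)\,dr.
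\]
\item[b)] For almost every $t$, $X(t)$ has no light cluster.
\end{itemize}
\end{definition}

\begin{remark}
As long as the partition $\pi(X)$ does not change, a) is exactly (\ref{masses}), the masses being the sizes of the clusters. We do not require heavy clusters to stay together, because this follows (Proposition \ref{stick}).

A weak solution of (\ref{ks}) for which each $b(X^i-X^j)$ is locally integrable in time is a Keller--Segel system. Indeed, each coordinate of $X^i-X^j$ is then a semimartingale with quadratic variation $2t$, so it spends no time at $0$.
\end{remark}

To connect the two definitions we need a form of It\^o's formula. For smooth $f$, set
\[
Lf(x)\equiv\frac12{\rm tr}\big(\Pi(x)D^2f(x)\big)+\sum_{i,j}b(x^i-x^j)\cdot\nabla_if(x).
\]
Fix a Keller--Segel system. Let $f$ be a smooth function on an open set $O\subset E$ such that $\Pi\nabla f=\nabla f$ and $Lf$ is locally bounded on $O$. We say that $f$ is {\em regular on\/} $O$ if
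\begin{equation}\label{ito}
f(X(\tau))-f(X(\sigma))=\int_\sigma^\tau\nabla f(X)\cdot dW+\int_\sigma^\tau Lf(X)\,dt\qquad\mbox{on }\{\sigma<\tau\}
\end{equation}
whenever $\sigma\leq\tau$ are bounded stopping times such that, on $\{\sigma<\tau\}$, $X$ stays in a fixed compact subset of $O$ during $[\sigma,\tau]$.

Regularity is a local property, as one sees by cutting $[\sigma,\tau]$ at successive exit times from finitely many small balls. By the ordinary It\^o formula and the identity $\Pi\nabla f=\nabla f$, a smooth function of finitely many regular functions is regular.

\begin{lemma}\label{regular}
For every $S$, the function $I_S$ and the coordinates of $m_S$ are regular on $O_S$. Every $f\in\mathcal A$ is regular on $E$.
\end{lemma}

\begin{proof}
For $m_S$ this is Definition \ref{ksdef} a). On $O_S$ we have $\Pi\nabla I_S=\nabla I_S$, $|\nabla I_S|^2=4I_S$ and
\begin{equation}\label{LI}
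LI_S(x)=d(p-1)-2aq+2\sum_{i\in S,\,j\notin S}(x^i-m_S(x))\cdot b(x^i-x^j).
\end{equation}
Here $p$ is the number of clusters of $x$ contained in $S$, and $q$ is the number of unordered pairs in $S$ with $x^i\neq x^j$. In particular, $LI_S$ is locally bounded on $O_S$ and vanishes where $I_S$ does.

We prove regularity of $I_S$ by induction on $|S|$, the case $|S|=1$ being trivial. Near a point of $O_S\cap\{I_S>0\}$, the set $S$ splits into smaller isolated sets. By (\ref{split}) and the induction hypothesis, $I_S$ is regular on $O_S\cap\{I_S>0\}$. The function $g_n(I_S)$ vanishes near $\{I_S=0\}$, so it is regular on all of $O_S$. By (\ref{yw}),
\[
\nabla g_n(I_S)\to\nabla I_S,\qquad Lg_n(I_S)=g_n'(I_S)\,LI_S+2I_S\,g_n''(I_S)\to LI_S,
\]
pointwise and boundedly on compact subsets of $O_S$. Hence (\ref{ito}) passes to the limit.

The last assertion follows from (\ref{local}).
\end{proof}

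For each partition, the set of configurations with that partition is covered by countably many balls $U_x$ centered in it. We can therefore write $E$ as a disjoint union of Borel sets
\[
V_n\subset U_{y_n}\cap\{y:\pi(y)=\pi(y_n)\},\qquad n\geq1.
\]
Set $F_n(y)\equiv\chi_{y_n}(y)\,\Pi(y_n)y$. The coordinates of $F_n$ belong to $\D$, and the Jacobian of $F_n$ at $y\in V_n$ is $\Pi(y)$. By Lemma \ref{regular}, every Keller--Segel system satisfies
\begin{equation}\label{recover}
\int_0^t\Pi(X)\,dW=\sum_n\int_0^t\one_{V_n}(X)\big(dF_n(X)-LF_n(X)\,ds\big).
\end{equation}

\begin{theorem}\label{equiv}
If $(X,W)$ is a Keller--Segel system, then $X$ is a $0$-solution of the constrained problem. Conversely, if $X$ is a $0$-solution, then an extension of the probability space carries a $W$ such that $(X,W)$ is a Keller--Segel system.
\end{theorem}

\begin{proof}
Let $c_{ij}(x)\equiv a-d/|S|$ if $i$ and $j$ belong to the same cluster $S$ of $x$, and let $c_{ij}(x)\equiv0$ otherwise. Let $f$ be as in (\ref{local}). Since $\nabla I_S(x)=0$ for $S\in\pi(x)$,
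\[
\frac12\Delta f(x)-\frac12{\rm tr}\big(\Pi(x)D^2f(x)\big)=\sum_{S\in\pi(x)}d(|S|-1)\frac{\partial\varphi}{\partial I_S}.
\]
Together with Lemma \ref{test} b), this gives
\[
Af(x)-Lf(x)=\sum_{S\in\pi(x)}\delta(|S|)\frac{\partial\varphi}{\partial I_S}=-\sum_{i<j}c_{ij}(x)B_{ij}f(x).
\]
For a Keller--Segel system, $\Lambda_{ij}\equiv\int c_{ij}(X)\,dt$ is nondecreasing by Definition \ref{ksdef} b). The first assertion now follows from Lemma \ref{regular}.

Conversely, let $X$ be a $0$-solution. Property b) is Theorem \ref{timechange} a). As in Remark \ref{bracket}, $d\langle M_f,M_g\rangle=\nabla f\cdot\nabla g\,(X)\,dt$. Hence the orthogonal series
\[
M\equiv\sum_n\int\one_{V_n}(X)\,dM_{F_n}
\]
converges to a continuous martingale in $E$. It satisfies $d\langle M,M\rangle=\Pi(X)\,dt$ and, for $f\in\D$, $d\langle M,M_f\rangle=\nabla f(X)\,dt$. Let $W'$ be an independent Brownian motion in $E$. By L\'evy's theorem,
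\[
W\equiv M+\int({\rm Id}-\Pi(X))\,dW'
\]
is a Brownian motion. Moreover $M_f=\int\nabla f(X)\cdot dW$, because the difference has zero quadratic variation.

Let $x\in O_S$. On $U_x$, each coordinate of $\sum_{i\in S}y^i$ agrees with some $f\in\D$. On that ball, $Af$ is the corresponding coordinate of $\sum_{i\in S,j\notin S}b(y^i-y^j)$. Also $B_{ij}f=0$ there, unless exactly one of $i,j$ is in $S$, and in that case $\Lambda_{ij}$ does not increase while $X\in U_x$. Thus a) holds on every interval during which $X$ stays in $U_x$. Countably many such balls cover $O_S$, so a) holds in general.
\end{proof}

\begin{proposition}\label{stick}
For every Keller--Segel system, the following holds almost surely. If $S$ is heavy and $I_S(X(t_0))=0$, then $I_S(X(t))=0$ for all $t\geq t_0$. If $aN\geq d$, then $X$ reaches $E_*$ in finite time.
\end{proposition}

\begin{proof}
Let $S$ be heavy and $k=|S|$. If the clusters in $S$ have sizes $k_1,\ldots,k_p$, then $2q=\sum_lk_l(k-k_l)\geq k(p-1)$ in (\ref{LI}). Hence
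\[
d(p-1)-2aq\leq(p-1)(d-ak)\leq0.
\]
Fix $i_0\in S$. Since $\sum_{i\in S}(x^i-m_S)=0$, we may replace $b(x^i-x^j)$ by $b(x^i-x^j)-b(x^{i_0}-x^j)$ in (\ref{LI}). The function $b$ is Lipschitz outside any neighborhood of $0$. Therefore $LI_S\leq C_GI_S$ on each bounded open set $G$ with closure in $O_S$.

It follows that, for fixed $s$, the process $e^{-C_Gt}I_S(X(t))$, $t\geq s$, stopped when $X$ is first outside $G$, is a nonnegative supermartingale. It therefore stays at $0$ after reaching it. Let $s$ range over the nonnegative rationals and $G$ over a sequence that exhausts $O_S$. We find that, almost surely, whenever $S$ is a heavy cluster of $X(t)$, $I_S(X)$ vanishes on some interval $[t,t+\eta]$ with $\eta>0$.

Now let $S$ be heavy with $I_S(X(t_0))=0$, and let $t_1$ be the supremum of the $t$ such that $I_S(X)$ vanishes on $[t_0,t]$. If $t_1$ were finite, $S$ would be contained in a heavy cluster of $X(t_1)$. That cluster would persist beyond $t_1$, a contradiction.

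If $aN\geq d$, then $LI\leq0$ on $E$. Until it hits $0$, the process $\rho\equiv\sqrt{I(X)}$ satisfies $d\rho=d\beta+(LI(X)-1)\,dt/(2\rho)$ for a real Brownian motion $\beta$. So $\rho$ hits $0$ no later than $\rho(0)+\beta$ does.
\end{proof}

\subsection{Closure properties of $\Gamma$}

Let $\Gamma_x$ be the set of distributions of Keller--Segel systems $(X,W)$ with $X(0)=x$.

\begin{lemma}\label{closure}
\begin{itemize}
\item[a)] Each $\Gamma_x$ is nonempty, and $\bigcup_{x\in K}\Gamma_x$ is compact for compact $K$. There is a Borel map $x\mapsto P_x\in\Gamma_x$.
\item[b)] Let $(X,W)$ be a Keller--Segel system and $\tau$ a stopping time. Almost surely on $\{\tau<\infty\}$, the conditional distribution of $(X(\tau+\cdot),W(\tau+\cdot)-W(\tau))$ given $\F_\tau$ belongs to $\Gamma_{X(\tau)}$.
\item[c)] The class of Keller--Segel systems is preserved by a common translation of all the particles, and by the scaling $(X,W)\mapsto r^{-1}(X,W)(r^2\,\cdot)$.
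\end{itemize}
\end{lemma}

\begin{proof}
The pairs of paths that satisfy Definition \ref{ksdef} a) form a closed set, and those that satisfy b) form a Borel set. Both sets are preserved by time shifts. The process $W$ is a Brownian motion for the filtration of $(X,W)$ if and only if countably many identities
\[
\EE\Big[\Big(e^{\sqrt{-1}\,\xi\cdot(W(t)-W(s))}-e^{-|\xi|^2(t-s)/2}\Big)\Phi\Big]=0
\]
hold, with $\Phi$ a bounded continuous function of the paths up to time $s$. These identities hold for the conditional distributions in b), which proves b).

The identities also pass to weak limits. By Theorems \ref{equiv} and \ref{timechange}, $\Gamma_x$ is nonempty, the union in a) is tight, and its limit points satisfy Definition \ref{ksdef} b). So the union is compact. A compact-valued map with this property has a Borel selection (\cite{SV79}, Lemma 12.1.8 and Theorem 12.1.10). Part c) holds because only differences of positions enter the drift and $b$ is homogeneous of degree $-1$.
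\end{proof}

\section{The uniqueness theorem}\label{uniq}

We say that {\em uniqueness holds for $k$ particles\/} if, for Keller--Segel systems of $k$ particles, the initial configuration determines the distribution of $X$. The constants $a$ and $d$ are the same for all $k$. A single particle is a Brownian motion, so uniqueness holds for $k=1$. Up to Theorem \ref{main}, we work under the following induction hypothesis.

\begin{condition}\label{ind}
$N\geq2$, and uniqueness holds for $k$ particles for every $k<N$.
\end{condition}

\subsection{Uniqueness up to a total collision}

The proof of the next lemma is the classical argument that uniqueness implies a martingale representation \cite{JY77}; compare Theorem 4.10.1 of \cite{EK86}.

\begin{lemma}\label{indep}
Let $(X',W')$ and $(X'',W'')$ be Keller--Segel systems for the same filtration, each with fewer than $N$ particles and a deterministic initial configuration. If $(W',W'')$ is a standard Brownian motion for that filtration, then $X'$ and $X''$ are independent.
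\end{lemma}

\begin{proof}
Let $\Phi'$ be a bounded Borel functional of $X'$. The Kunita--Watanabe decomposition gives
\[
\EE[\Phi'|\F_t]=\EE[\Phi']+J(t)+K(t),
\]
where $J$ is a stochastic integral with respect to $W'$, and $K$ is a square integrable martingale of mean zero that is strongly orthogonal to $W'$. The initial value and the jumps of $K$ are bounded. So there are finite stopping times $T_n\uparrow\infty$ such that $K(\cdot\wedge T_n)$ is bounded.

For small $c>0$, $(1+cK(T_n))\cdot\PP$ is a probability measure equivalent to $\PP$. By orthogonality, $W'$ is still a Brownian motion under it. Hence $(X',W')$ is still a Keller--Segel system and, by Condition \ref{ind}, the expectation of $\Phi'$ does not change. Therefore
\[
0=\EE[\Phi'K(T_n)]=\EE[K(T_n)^2],
\]
and $K=0$.

In the same way, if $\Phi''$ is a bounded functional of $X''$, then $\EE[\Phi''|\F_t]$ is a constant plus a stochastic integral with respect to $W''$. The two bounded martingales have zero covariation, so $\EE[\Phi'\Phi'']=\EE[\Phi']\,\EE[\Phi'']$.
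\end{proof}

Let $\tau_*\equiv\inf\{t\geq0:X(t)\in E_*\}$.

\begin{lemma}\label{stopped}
For every $x\in E$, the distribution of $X(\cdot\wedge\tau_*)$ is the same under all elements of $\Gamma_x$.
\end{lemma}

\begin{proof}
We may assume that $x\notin E_*$. Two of the particles are then at distance at least $\sqrt{I(x)/N}$. Projecting on the line through them, we can split the particles into two nonempty groups $S$ and $S^c$ at distance at least $\sqrt{I(x)}/N^{3/2}$ from each other. The closed ball of radius $\sqrt{I(x)}/(3N^2)$ around $x$ is thus contained in $O_S$. Let $\tau_1$ be the first time at which $X$ reaches the boundary of this ball. Fix $T>0$ and set $\zeta\equiv\tau_1\wedge T$.

For $y$ in the ball, let $u^i(y)$ be the sum of $b(y^i-y^j)$ over the $j$ in the group that does not contain $i$. Then $u$ is bounded and $\Pi u=u$. Define $\QQ$ by
\begin{equation}\label{girs}
\frac{d\QQ}{d\PP}=\exp\Big(-\int_0^\zeta u(X)\cdot dW-\frac12\int_0^\zeta|u(X)|^2dt\Big).
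\end{equation}
Under $\QQ$, $\widetilde W\equiv W+\int_0^{\cdot\wedge\zeta}u(X)\,dt$ is a Brownian motion. Up to time $\zeta$, each group satisfies a) and b) of Definition \ref{ksdef} as a system of its own, driven by its own components of $\widetilde W$.

On an extension of the probability space, continue the two systems and their Brownian motions after time $\zeta$, conditionally independently given $\F_\zeta$, by means of the Borel families of Lemma \ref{closure} a). Lemma \ref{indep} applies to the continued systems, so they are independent. By Condition \ref{ind}, their joint distribution is determined by $x$. Hence so is the distribution of $X(\cdot\wedge\zeta)$ under $\QQ$.

By (\ref{recover}) and $\Pi u=u$,
\[
\int_0^\zeta u(X)\cdot dW=\sum_n\int_0^\zeta\one_{V_n}(X)\,u(X)\cdot\big(dF_n(X)-LF_n(X)\,dt\big),
\]
with convergence in probability. The integrands and integrators on the right are functions of $X$ alone, so these integrals can be constructed on the path space of $X(\cdot\wedge\zeta)$. The joint distribution of $X(\cdot\wedge\zeta)$ and (\ref{girs}) under $\QQ$ is therefore determined by $x$. It follows that the distribution of $X(\cdot\wedge\zeta)$ under $\PP$ is determined by $x$. Letting $T\to\infty$, the same is true of $X(\cdot\wedge\tau_1)$.

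Repeat the construction from $X(\tau_1)$ to obtain $\tau_2$, and so on. By Lemma \ref{closure} b) and induction, $x$ determines the distribution of $X(\cdot\wedge\tau_n)$ for every $n$. Clearly $\tau_n\leq\tau_*$. If $\tau_n\uparrow t<\infty$, then $\sqrt{I(X(\tau_n))}=3N^2|X(\tau_{n+1})-X(\tau_n)|\to0$, so $t=\tau_*$. Thus $\tau_n\uparrow\tau_*$.
\end{proof}

\subsection{Leaving a light total collision}

In this subsection we assume that $aN<d$, and we write $\delta\equiv\delta(N)>0$. Let
\[
H\equiv\{x\in E:m(x)=0\},\qquad Z^i\equiv X^i-m(X),\qquad\sigma_r\equiv\inf\{t\geq0:|Z(t)|=r\},
\]
and let $\Sigma$ be the unit sphere of $H$. Then $Z$ takes values in $H$ and $|Z|^2=I(X)$. By Lemma \ref{stopped} and translation invariance, the distribution of $Z(\cdot\wedge\tau_*)$ depends only on $z=Z(0)$. We write $\PP_z$ and $\EE_z$ for probabilities and expectations that involve only this stopped process.

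There are no heavy groups, so at almost every time the particles occupy distinct positions. By Lemma \ref{regular} and (\ref{LI}), $|Z|^2$ is a squared Bessel process of dimension $\delta$. Set $\gamma\equiv(2-\delta)^+<2$. We will use two standard facts about such processes (\cite{RY99}, Chapter XI):
\begin{equation}\label{bessel}
\PP_z\{\sigma_r<\tau_*\}=(|z|/r)^\gamma\ \mbox{ if }0<|z|\leq r,\qquad\EE[\sigma_r]=r^2/\delta\ \mbox{ if }Z(0)=0.
\end{equation}
With $p\equiv2^{-\gamma}$, the formula
\[
Q(z,C)\equiv p^{-1}\,\PP_z\{\sigma_2<\tau_*,\ Z(\sigma_2)/2\in C\}
\]
therefore defines a Markov kernel on $\Sigma$.

\begin{lemma}\label{doeblin}
There are $c>0$ and a probability measure $\nu_0$ on $\Sigma$ such that $Q(z,\cdot)\geq c\,\nu_0$ for all $z\in\Sigma$.
\end{lemma}

\begin{proof}
Let $O$ be the set of $z\in H$ with $|z|<2$ and $z^i\neq z^j$ for all $i\neq j$. It is a ball with finitely many subspaces of codimension $d\geq2$ removed, so it is connected. Let $O_n$ be open sets that increase to $O$ and have compact closure in $O$.

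Let $G_n$ be the set of paths for which there is a $t$ such that $Z(t)\in O_n$ and $0<|Z|<2$ on $[0,t]$. These sets are open and increasing. By Definition \ref{ksdef} b), their union has probability one under each $P\in\bigcup_{z\in\Sigma}\Gamma_z$. The open sets $\{P:P(G_n)>1/2\}$ thus cover this compact family. Hence we can fix $n$ such that $P(G_n)>1/2$ for all its members.

For a Borel set $C\subset\Sigma$ and $0<|z|<2$, let
\[
w_C(z)\equiv\PP_z\{\sigma_2<\tau_*,\ Z(\sigma_2)/2\in C\}.
\]
By Definition \ref{ksdef} a), while $Z$ is in $O$ it is a Brownian motion in $H$ with a smooth drift. By Lemma \ref{closure} b), in each closed ball contained in $O$, $w_C$ is the mean of its boundary values under the exit distribution of this diffusion. So $w_C$ is a nonnegative solution in $O$ of the corresponding elliptic equation. Fix $z_0\in O$. Harnack's inequality gives $c'>0$, independent of $C$, such that $w_C\geq c'w_C(z_0)$ on $\overline O_n$.

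Stopping at the hitting time of $\overline O_n$, we obtain $w_C(z)\geq c'w_C(z_0)/2$ for all $z\in\Sigma$. The measure $C\mapsto w_C(z_0)$ is nonzero by (\ref{bessel}), and the lemma follows.
\end{proof}

By Lemma \ref{doeblin}, $Q$ has a unique invariant probability measure $\mu$, and $\|\nu Q-\mu\|\leq(1-c)\|\nu-\mu\|$ for every probability measure $\nu$ on $\Sigma$.

\begin{lemma}\label{exit}
For every $x\in E_*$, every element of $\Gamma_x$ and every $r>0$, the distribution of $Z(\sigma_r)/r$ is $\mu$.
\end{lemma}

\begin{proof}
Denote this distribution by $\nu_r$. Let $e(r)\leq2$ be the supremum of $\|\nu_r-\mu\|$ over all $x\in E_*$ and all elements of $\Gamma_x$. Let $T_r$ be the first return to $E_*$ after $\sigma_r$.

By Lemma \ref{closure} b) and c), the event $\{\sigma_{2r}<T_r\}$ contributes $p\,\nu_rQ$ to $\nu_{2r}$. Its complement has probability $1-p$, and on it the process after time $T_r$ is again a Keller--Segel system starting in $E_*$. Therefore
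\[
e(2r)\leq p(1-c)\,e(r)+(1-p)\,e(2r),
\]
that is, $e(2r)\leq(1-c)e(r)$. Consequently $e(r)\leq(1-c)^ne(2^{-n}r)\leq2(1-c)^n$ for all $n$.
\end{proof}

We now take the first step of the selection in Section 4 of \cite{CK19}. For $\alpha>0$ and $h\in C_b(H)$, let
\[
v_h\equiv\max_{P\in\Gamma_0}\EE^P\Big[\int_0^\infty e^{-\alpha t}h(Z(t))\,dt\Big].
\]
The maximum is attained because $\Gamma_0$ is compact. Its value does not change if $0$ is replaced by another point of $E_*$. The corresponding minimum is $-v_{-h}$.

\begin{lemma}\label{extremal}
$v_h=-v_{-h}$.
\end{lemma}

\begin{proof}
Let $R_h(z)\equiv\EE_z[\int_0^{\tau_*}e^{-\alpha t}h(Z(t))\,dt]$. For $h=1$ this depends only on $r=|z|$. We denote it by $g(r)$, so that
\[
\alpha g(r)=1-\EE_z[e^{-\alpha\tau_*}].
\]
Restarting at $\sigma_1$ and using (\ref{bessel}), we get
\begin{equation}\label{glow}
g(r)\geq r^\gamma g(1)>0,\qquad0<r\leq1.
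\end{equation}

Select a maximizing $P$ and cut the integral at $\sigma_r$ and $T_r$. By Lemma \ref{closure} b),
\[
v_h\leq\|h\|\,\EE[\sigma_r]+\EE\big[e^{-\alpha\sigma_r}R_h(Z(\sigma_r))\big]+v_h\,\EE[e^{-\alpha\sigma_r}]\,(1-\alpha g(r)).
\]
Both $|R_h|$ and $|v_h|$ are at most $\|h\|/\alpha$. So replacing $e^{-\alpha\sigma_r}$ by $1$ changes each of the last two terms by at most $\|h\|\,\EE[\sigma_r]$. Lemma \ref{exit} and (\ref{bessel}) then give
\[
\alpha g(r)\,v_h\leq\int_\Sigma R_h(rz)\,\mu(dz)+\frac{3\|h\|r^2}\delta.
\]
Add the same inequality for $-h$. The integrals cancel, and (\ref{glow}) yields
\[
0\leq v_h+v_{-h}\leq\frac{6\|h\|}{\alpha\,\delta\,g(1)}\,r^{2-\gamma}.
\]
Since $\gamma<2$, letting $r\to0$ completes the proof.
\end{proof}

\subsection{Well-posedness and the Markov property}

\begin{theorem}\label{main}
Let $d\geq2$, $N\geq1$ and $a>0$. For every $x\in E$ there is a Keller--Segel system with $X(0)=x$, and the distribution $\mathbf P_x$ of $X$ is unique. It is also the distribution of every $0$-solution of the constrained martingale problem that starts from $x$.

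The map $x\mapsto\mathbf P_x$ is weakly continuous, and the family $\{\mathbf P_x\}$ is strong Markov. Under $\mathbf P_x$, light collisions take no time and heavy clusters never split. If $aN\geq d$, all the particles merge in finite time.
\end{theorem}

\begin{proof}
Existence is Lemma \ref{closure} a). For uniqueness, assume Condition \ref{ind}.

Suppose first that $aN\geq d$. Lemma \ref{stopped} determines the distribution of $X$ up to $\tau_*$. After $\tau_*$, the particles stay together by Proposition \ref{stick}. By Definition \ref{ksdef} a), their common position has the same increments as $\overline W\equiv m(W)$. After $\tau_*$ these increments form a Brownian motion of variance $1/N$ independent of $\F_{\tau_*}$. So the distribution of $X$ is determined.

Suppose now that $aN<d$, and let $z=Z(0)$. By Lemmas \ref{closure} b) and \ref{extremal}, under every element of $\Gamma_x$,
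\[
\EE\Big[\int_0^\infty e^{-\alpha t}h(Z(t))\,dt\Big]=R_h(z)+v_h\,\EE_z[e^{-\alpha\tau_*}].
\]
By uniqueness of Laplace transforms and path continuity, the distribution of $Z(t)$ depends only on $t$ and $z$. Applying Lemma \ref{closure} b) at fixed times, we see that $z$ determines all the finite dimensional distributions of $Z$.

Since $m(X)=m(x)+\overline W$, it remains to show that $Z$ and $\overline W$ are independent. Let $\Phi$ be a functional of $\overline W$ with mean one, bounded above and bounded away from zero. The martingale $\EE[\Phi|\F_t]$ is a constant plus a stochastic integral with respect to $\overline W$. Hence $(W^i-\overline W)_{i\leq N}$ remains an $\{\F_t\}$-Brownian motion in $H$ under $\Phi\cdot\PP$. On an extension of that probability space, let $\beta$ be an independent Brownian motion in $\R^d$ of variance $1/N$. Then
\[
\big((Z^i+\beta)_{i\leq N},\ (W^i-\overline W+\beta)_{i\leq N}\big)
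\]
is a Keller--Segel system starting from $z$ whose centered process is $Z$. So $Z$ has the same distribution under $\Phi\cdot\PP$ as under $\PP$. This proves the independence and completes the induction.

The statement about $0$-solutions follows from Theorem \ref{equiv}. Given uniqueness, continuity follows from Lemma \ref{closure} a), and the strong Markov property from Lemma \ref{closure} b). The path properties are Definition \ref{ksdef} b) and Proposition \ref{stick}.
\end{proof}

\begin{corollary}\label{conv}
Let $\epsilon_n\to0$ and $x_n\to x$, and let $X_n$ be an $\epsilon_n$-solution of the constrained martingale problem with $X_n(0)=x_n$. Then the distribution of $X_n$ converges weakly to $\mathbf P_x$ on $C([0,\infty),E)$.
\end{corollary}

\begin{proof}
The sequence is relatively compact by Theorem \ref{timechange} b), and by Theorem \ref{main} its only limit point is $\mathbf P_x$.
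\end{proof}

\begin{remark}
The assumption $d\geq2$ enters through the connectedness of $O$ in Lemma \ref{doeblin}, and it cannot be dropped. Let $d=1$, $N=2$ and $a<1/2$, and let $\rho$ be an instantaneously reflecting Bessel process of dimension $1-2a$ starting from $0$. With an independent Brownian center of mass, both $X^1-X^2=\sqrt2\rho$ and $X^1-X^2=-\sqrt2\rho$ satisfy Definition \ref{ksdef}.
\end{remark}

\section{Examples of regularization}\label{examples}

\subsection{Regularized forces}

Let $\kappa_n:[0,\infty)\to(-\infty,1]$ be Borel functions with $|\kappa_n(r)|\leq C_nr$, such that $\kappa_n\to1$ uniformly on $[\eta,\infty)$ for every $\eta>0$. The equation
\begin{equation}\label{reg}
dX_n^i=dW^i+\sum_{j\neq i}\kappa_n(|X_n^i-X_n^j|)\,b(X_n^i-X_n^j)\,dt,\qquad X_n(0)=x_n,
\end{equation}
has a bounded drift, so it has a weak solution, unique in distribution. The choice $\kappa_n(r)=r^2/(r^2+\eta_n^2)$, with $\eta_n\to0$, is the regularization of \cite{FJ17}. Negative values of $\kappa_n$ are allowed, so the force may also be strongly repulsive at short range.

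\begin{theorem}\label{soft}
If $x_n\to x$, then the distribution of the solution of (\ref{reg}) converges weakly to $\mathbf P_x$.
\end{theorem}

\begin{proof}
By It\^o's formula, (\ref{constrmg}) is a martingale for
\[
\Lambda_{ij}(t)\equiv a\int_0^t\big(1-\kappa_n(|X_n^i-X_n^j|)\big)\,ds,
\]
and these processes are nondecreasing. Choose $\epsilon_n\to0$ so slowly that, for large $n$, $a(1-\kappa_n(r))\leq\epsilon_n$ for all $r>\epsilon_n$. Then $X_n$ is an $\epsilon_n$-solution, and Corollary \ref{conv} applies.
\end{proof}

\subsection{Hard spheres}

Suppose instead that the force is unchanged, but the particles are impenetrable balls of diameter $\epsilon_n$. Then $|X_n^i-X_n^j|\geq\epsilon_n$ for $i\neq j$, and
\begin{equation}\label{spheres}
dX_n^i=dW^i+\sum_{j\neq i}b(X_n^i-X_n^j)\,dt+\sum_{j\neq i}\frac{X_n^i-X_n^j}{\epsilon_n}\,d\ell_{ij},\qquad X_n(0)=x_n.
\end{equation}
Here $\ell_{ij}=\ell_{ji}$ is continuous, adapted and nondecreasing, starts from $0$, and increases only when balls $i$ and $j$ touch. For a bounded Lipschitz drift, such a system has a unique solution from every configuration of nonoverlapping balls \cite{ST86}. This covers (\ref{spheres}), since $b$ is bounded and Lipschitz on $\{|z|\geq\epsilon_n\}$.

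The control is now singular with respect to Lebesgue measure. Because of the slower clock, no estimate on the collision local times is needed.

\begin{theorem}\label{hard}
If $\epsilon_n\to0$ and $x_n\to x$, then the distribution of the solution of (\ref{spheres}) converges weakly to $\mathbf P_x$.
\end{theorem}

\begin{proof}
In It\^o's formula for $f\in\D$, the contact between balls $i$ and $j$ contributes
\[
\epsilon_n^{-1}(X_n^i-X_n^j)\cdot(\nabla_if-\nabla_jf)(X_n)\,d\ell_{ij}=\epsilon_nB_{ij}f(X_n)\,d\ell_{ij}.
\]
Hence $X_n$ is an $\epsilon_n$-solution with $\Lambda_{ij}\equiv\epsilon_n\ell_{ij}$, and Corollary \ref{conv} applies.
\end{proof}

\end{document}
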